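\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSL}{PSL}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\eps{\varepsilon}
\def\H{\mathbb H}
\def\R{\mathbb R}
\def\NN{\mathcal N}

\title{Volume, proper actions and hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study discrete groups acting properly on $\SO_0(n,1)$ by left and right multiplication. We show that for every $n\geq2$, a torsion free group acting with finite covolume is the graph of a representation of a lattice in $\SO_0(n,1)$. This answers a question of Tholozan for torsion free groups, and is new already for three dimensional anti-de Sitter space. Moreover, every such action is sharp, and the quotient fibers over a hyperbolic manifold of finite volume.
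\end{abstract}

\maketitle

\section{Introduction}

Let $G=\SO_0(n,1)=\Isom^+(\H^n)$, and let $G\times G$ act on $G$ by $(a,b)\cdot g=agb^{-1}$. We call a discrete subgroup $\Delta<G\times G$ \emph{proper} if this action of $\Delta$ is properly discontinuous. The quotient $\Delta\backslash G$ then inherits a pseudo-Riemannian metric and a volume. For $n=2$ it is an anti-de Sitter $3$-manifold or orbifold, and for $n=3$ it is a complex space form modeled on $\PSL_2(\mathbb C)$.

A basic principle in the Riemannian theory is that finite volume forces finite generation. It is due to Siegel \cite{Si} for Fuchsian groups, to Garland and Raghunathan \cite{GR} in rank one, and to Kazhdan \cite{Kaz} in higher rank. Tholozan \cite[Question 5.1]{Th} asked whether it survives for proper actions on homogeneous spaces with noncompact isotropy. In the same section he singled out the case of $\SO_0(n,1)$, and asked whether proper groups of finite covolume are geometrically finite.

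The structure of proper groups has been studied since the work of Kulkarni and Raymond \cite{KR}. Kassel \cite{Ka} proved that a torsion free proper group is, after possibly exchanging the factors, a graph
\[\Ga_\rho=\{(\ga,\rho(\ga)):\ga\in\Ga\},\]
where $\Ga<G$ is discrete and $\rho:\Ga\to G$ is a homomorphism. When $\Ga$ is geometrically finite, Gu\'eritaud and Kassel \cite{GK} showed that properness is equivalent to the existence of a $\rho$-equivariant map of $\H^n$ with Lipschitz constant less than $1$. Tholozan \cite{Th} used this map to compute the volume. However, there are infinitely generated proper groups for which no such map exists \cite[Section 10.1]{GK}, and these results do not apply to them. The recent sharpness theorem of Kassel and Tholozan \cite{KT} concerns cocompact actions, where finite generation is automatic.

The purpose of this paper is to remove the finiteness hypothesis. We prove the following.

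\begin{theorem}\label{thm:main}
Let $n\geq2$, and let $\Delta<G\times G$ be a torsion free proper group such that $\Delta\backslash G$ has finite volume. Then, after possibly exchanging the factors, $\Delta=\Ga_\rho$ for a lattice $\Ga<G$. In particular, $\Delta$ is finitely presented.
\end{theorem}

By a \emph{contraction} we mean a $1$-Lipschitz map $f:\H^n\to\H^n$. We write $\Jac f$ for its signed Jacobian, which is defined almost everywhere. We will construct an equivariant contraction for an arbitrary proper graph, and bound an integral of its Jacobian by the volume of the quotient. This reduces Theorem \ref{thm:main} to a statement in hyperbolic geometry.

\begin{theorem}\label{thm:contraction}
Let $\Ga<G$ be a torsion free discrete group whose limit set is $\partial_\infty\H^n$. Let $\rho:\Ga\to G$ be a homomorphism such that, for a point $O\in\H^n$,
\begin{equation}\label{eq:proper}
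d(O,\ga O)-d(O,\rho(\ga)O)\longrightarrow+\infty\quad\text{as }\ga\to\infty\text{ in }\Ga.
\end{equation}
If there is a $\rho$-equivariant contraction $f$ with $\int_{\Ga\backslash\H^n}(1-\Jac f)<\infty$, then $\Ga$ is a lattice.
\end{theorem}

Locally, a contraction loses at most a constant times as much length as volume. So if it loses a finite total volume, we expect it to lose a bounded length along minimizing geodesics, and this conflicts with \eqref{eq:proper} when the thick part is noncompact. The difficulty is in the thin part, where a large loss of length could a priori cost very little volume. For $n\geq3$ we bound the loss inside a thin component by an integral along its boundary. The kernel of this integral is a truncated Poincar\'e series of the stabilizer of the component, with exponent close to $n-1$. Along minimizing geodesics the orbits of the stabilizer grow with exponent at most $n-2$, so the kernel decays exponentially.

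\begin{corollary}\label{cor:class}
Up to exchanging the factors, the torsion free proper groups of finite covolume are exactly the graphs $\Ga_\rho$, where $\Ga<G$ is a torsion free lattice and $\rho$ admits an equivariant map of $\H^n$ with Lipschitz constant less than $1$. For such a group:
\begin{enumerate}
\item The quotient $\Ga_\rho\backslash G$ is a bundle with fiber $\SO(n)$ over $\Ga\backslash\H^n$.
\item The action is sharp in the sense of \cite{KK}, that is, $d(O,\rho(\ga)O)\leq L\,d(O,\ga O)+C$ for some $L<1$, some $C$, and all $\ga\in\Ga$.
\end{enumerate}
\end{corollary}

\begin{remark}
Our results extend at once to virtually torsion free groups. Selberg's lemma is not available before finite generation is known, and we do not treat groups which are not virtually torsion free.
\end{remark}

\subsection*{Organization of the paper}
Section \ref{sec:pre} collects the background. In Section \ref{sec:map}, we construct the contraction and relate it to the volume. In Section \ref{sec:local}, we prove local estimates for contractions, and in Section \ref{sec:thin} we apply them to the thin part. Theorems \ref{thm:main}, \ref{thm:contraction} and Corollary \ref{cor:class} are proved in Section \ref{sec:proof}. Section \ref{sec:further} contains examples and remaining questions.

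\section{Preliminary}\label{sec:pre}

We write $\NN_R(W)$ for the closed $R$-neighborhood of a set $W$. Unless a measure is indicated, integrals are taken with respect to hyperbolic volume. The letter $C$ denotes a constant that may change from line to line. In Sections \ref{sec:local} and \ref{sec:thin} it depends only on $n$ and on the parameters shown as subscripts.

\subsection{Proper actions}
We use the two results mentioned in the introduction in the following form.

\begin{theorem}[{\cite[Theorem 1.3]{Ka}}]\label{thm:Kassel}
A torsion free discrete subgroup of $G\times G$ is proper if and only if, up to exchanging the factors, it is a graph $\Ga_\rho$ with $\Ga$ discrete and \eqref{eq:proper} holds.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.8]{GK}}]\label{thm:GK}
If $\Ga<G$ is a lattice and $\rho$ satisfies \eqref{eq:proper}, then there is a $\rho$-equivariant map $\H^n\to\H^n$ with Lipschitz constant less than $1$.
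\end{theorem}

\subsection{Contractions}
By the Kirszbraun--Valentine theorem \cite{Va} (see also \cite[Section 3]{GK}), an $L$-Lipschitz map from a subset of $\H^n$ to $\H^n$ with $L\geq1$ extends to an $L$-Lipschitz map of $\H^n$. For a contraction $f$ we set
\begin{gather*}
D=1-\Jac f,\qquad \delta(p,q)=d(p,q)-d(fp,fq),\\
\eps(x)=\min_{g\in\Isom(\H^n)}\ \sup_{p\in B(x,1)}d(fp,gp).
\end{gather*}
These functions are nonnegative, and $\eps\leq2$. We call $\delta(p,q)$ the \emph{loss} of the segment $[p,q]$. By the triangle inequality, the loss of a segment is at least that of any subsegment.

We record two elementary facts. First, two isometries which are within $t$ of each other on $B(x,1/2)$ are within $C_Rt$ on $B(x,R)$, and their derivatives at $x$ are within $Ct$. Second, suppose the angle at $p$ between $fp$ and $q$ is at least $\pi/2+\alpha$, where $0<\alpha\leq\pi/2$. Convexity of the distance to $q$ gives $d(fp,q)\geq d(p,q)+d(p,fp)\sin\alpha$. Since $d(fp,fq)\leq d(p,q)$, we obtain
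\begin{equation}\label{eq:opposite}
d(p,fp)\sin\alpha\leq d(q,fq).
\end{equation}

\subsection{The thin part}\label{sec:prethin}
We refer to \cite[Chapter D]{BP} and \cite{Bo}. Let $\Ga<G$ be discrete and torsion free, and let $M=\Ga\backslash\H^n$. Fix $\mu\leq1$ smaller than the Margulis constant. A point of $\H^n$ is \emph{thin} if some nontrivial element of $\Ga$ moves it less than $\mu$, and \emph{thick} otherwise. The volume of $M$ is finite if and only if its thick part is compact.

Let $T\subset\H^n$ be a component of the thin part, with stabilizer $\Ga_T$. Then $T$ is the set of points moved less than $\mu$ by some nontrivial element of $\Ga_T$, and $\partial T$ is thick. If $\Ga_T$ is cyclic and loxodromic, we call $T$ a \emph{tube}. Otherwise $\Ga_T$ is parabolic and $T$ is a \emph{cusp}. In that case $\Ga_T$ acts cocompactly on an affine subspace of a horosphere, whose dimension is the \emph{rank}. It has an abelian subgroup, of index bounded in terms of $n$, which acts on this subspace by translations.

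Each nontrivial element of $\Ga$ moves points less than $\mu$ in at most one component. So the components form a locally finite family, and the map $\Ga_T\backslash\NN_R(T)\to M$ is proper for every $R$. If $x$ is within $R$ of a thick point, a packing argument shows that at most $C_R$ elements of $\Ga$ move $x$ by less than $2R+1$. Hence at most $C_R$ components meet $B(x,R)$.

\section{Construction of an equivariant contraction}\label{sec:map}

For geometrically finite groups, an equivariant extension theorem is proved in \cite{GK}. To handle arbitrary groups we extend at random and then average. Averaging random extensions is a familiar device in Lipschitz geometry, see \cite{LN}.

\begin{proposition}\label{prop:exists}
If $\Ga<G$ is discrete and torsion free and $\rho$ satisfies \eqref{eq:proper}, then there is a $\rho$-equivariant contraction.
\end{proposition}

\begin{proof}
We first describe one extension step. Let $Y$ be a random subset of a finite union of $\Ga$-orbits, and let $f:Y\to\H^n$ be a random $L$-Lipschitz map, with $L\geq1$. Assume that the law of $(Y,f)$ is invariant under $(Y,f)\mapsto(\ga Y,\rho(\ga)f\ga^{-1})$. Let $x$ be a point with $d(x,Y)\leq t$ almost surely, and let $L'>L$. We claim that $f$ has an $L'$-Lipschitz extension to $Y\cup\Ga x$ with invariant law.

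Choose $R$ with $L(R+2t)+2L't\leq L'R$, and call two points of $\Ga x\setminus Y$ adjacent if their distance is at most $R$. Give these points independent uniform labels in $[0,1]$. The graph has bounded degree, so almost surely it has no infinite path with decreasing labels. We may therefore define $f(p)$ recursively as the circumcenter of the set
\[\{z:\ d(z,fq)\leq L'd(p,q)\text{ for all }q\in Y\cup Y_p\},\]
where $Y_p$ consists of the neighbors of $p$ with smaller label. Two adjacent points at which $f$ has been defined satisfy the $L'$-Lipschitz condition by construction. So do two nonadjacent points $q,q'$, because passing through their nearest points in $Y$ gives
\[d(fq,fq')\leq L(d(q,q')+2t)+2L't\leq L'd(q,q').\]
Thus $f$ is $L'$-Lipschitz on $Y\cup Y_p$, and the displayed set is nonempty by the Kirszbraun--Valentine theorem. This proves the claim.

Now let $F$ be the finite symmetric set of $\ga\in\Ga$ with $d(O,\rho(\ga)O)>d(O,\ga O)$. Join $\ga$ to $\ga\varphi$ for every $\varphi\in F$, label $\Ga$ as above, and select an element if none of its neighbors with smaller label is selected. This gives a random maximal independent set $P\subset\Ga$ with invariant law. The map $\ga O\mapsto\rho(\ga)O$ is $1$-Lipschitz on $Y=PO$, and $P$ always meets $F\cup\{1\}$. Given $1<L_1<2$, we extend it to a random $L_1$-Lipschitz map on $\Ga O$. The distance $d(O,fO)$ is bounded in terms of $F$ and $\rho$ only.

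Replace each value by the barycenter of its law. The distance between the barycenters of two random points is at most their expected distance \cite{St}. So we obtain a deterministic equivariant $L_1$-Lipschitz map on $\Ga O$, with the same bound on $d(O,fO)$.

Repeat the extension and the averaging for a sequence of orbits with dense union, using constants $L_1<L_2<\cdots$. For every $L>1$ this yields an equivariant $L$-Lipschitz map of $\H^n$, with $d(O,fO)$ bounded independently of $L$. Let $L\to1$ and apply the Arzel\`a--Ascoli theorem.
\end{proof}

The next computation is due to Tholozan \cite{Th} when the Lipschitz constant is less than $1$. For a general contraction it survives as an inequality. We normalize the Haar measure so that $G\to\H^n$ has fibers of mass one.

\begin{proposition}\label{prop:volume}
Let $\Ga<G$ be discrete and torsion free, and suppose that $\Ga_\rho$ is proper. Every $\rho$-equivariant contraction $f$ satisfies
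\[\int_M\bigl(1+(-1)^n\Jac f\bigr)\leq\vol(\Ga_\rho\backslash G).\]
Equality holds if the Lipschitz constant of $f$ is less than $1$.
\end{proposition}

\begin{proof}
Choose a smooth map $s:\H^n\to G$ with $s(x)O=x$, and put
\[\Phi(x,k)=s(x)\,k\,s(fx)^{-1},\qquad x\in\H^n,\quad k\in\SO(n)=\operatorname{Stab}_G(O).\]
For fixed $x$, the element $g=\Phi(x,k)$ runs over the solutions of $gf(x)=x$. Suppose that $f$ is differentiable at $x$. Differentiating this equation shows that the Killing field $\dot gg^{-1}$ takes the value $(I-d_x(gf))\dot x$ at $x$. Varying $k$ gives the Killing fields which vanish at $x$. Hence the absolute Jacobian of $\Phi$ is $|\det(I-kB)|$, where $B$ is the matrix of $d_xf$ in the frames given by $s$. Since $\|B\|\leq1$, the determinant is nonnegative. As $\Lambda^i\R^n$ has no nonzero invariant vector for $0<i<n$,
\[\int_{\SO(n)}\det(I-kB)\,dk=1+(-1)^n\det B.\]

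If $\det(I-kB)\neq0$, then $x$ is the only fixed point of $gf$, because a contraction fixing two points fixes the segment between them. Moreover, if $gf$ fixes $x$, then $\ga g\rho(\ga)^{-1}f$ fixes $\ga x$. Restrict $\Phi$ to the pairs with nonzero Jacobian and with $x$ in a Borel fundamental domain of $\Ga$. Then $\Phi$ is injective, and its image meets each $\Ga_\rho$-orbit at most once. The area formula gives the inequality. If the Lipschitz constant is less than $1$, then every $gf$ has exactly one fixed point, so $\Phi$ is bijective and equality holds.
\end{proof}

\section{Approximation by isometries}\label{sec:local}

In this section $f$ is an arbitrary contraction. We regard $\H^n$ as a sheet of the hyperboloid in $\R^{n,1}$, so that $\langle p,q\rangle=-\cosh d(p,q)$.

\begin{lemma}\label{lem:gram}
If $V\subset B(x,R)$ is a ball of radius $1$, then
\[\eps(x)\leq C_R\int_{B(x,2)}\int_V\delta(p,q)\,dq\,dp.\]
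\end{lemma}

\begin{proof}
Denote the integral by $t$. We may assume that $t$ is small and that $fx=x$. All constants below may depend on $R$. By Markov's inequality, applied in $n+1$ small balls in general position, there are uniformly independent vectors $q_0,\dots,q_n\in V$ with $\int_{B(x,2)}\delta(\cdot,q_i)\leq Ct$. Let $S$ be the Lorentzian adjoint of the linear map $q_i\mapsto fq_i$. Then
\[\langle Sfp-p,q_i\rangle=\langle fp,fq_i\rangle-\langle p,q_i\rangle=O(\delta(p,q_i)),\]
so $\int_{B(x,2)}|Sfp-p|\leq Ct$. Choosing points $p_0,\dots,p_n$ in the same way shows that $S$ has a bounded inverse $P$. Thus $\int_{B(x,2)}|fp-Pp|\leq Ct$, and therefore
\[\int_{B(x,2)}|\langle Pp,Pp\rangle-\langle p,p\rangle|\leq Ct.\]
A quadratic form is determined by its values on $B(x,2)$. So $P^*P=I+O(t)$, and $P$ is within $Ct$ of an isometry $g$. After composing $f$ with $g^{-1}$, we have $\int_{B(x,2)}d(q,fq)\leq Ct$. For $p\in B(x,1)$, integrate \eqref{eq:opposite} with $\alpha=\pi/4$ over the admissible $q\in B(p,1)$. This gives $d(p,fp)\leq Ct$.
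\end{proof}

The next estimate is in the spirit of \cite{FJM}. The Lipschitz bound makes it linear in $D$, which is essential for us. We use the simplest case of the Kneser--Poulsen phenomenon, that of two balls.

\begin{lemma}\label{lem:rigid}
We have $\eps(x)\leq C\int_{B(x,10)}D$. When the integral is small, the approximating isometry preserves orientation.
\end{lemma}

\begin{proof}
Let $B=B(x,10)$ and $t=\int_BD$. We may assume that $t$ is small. Jacobians are weakly continuous, so a uniform limit of contractions with $t\to0$ has Jacobian $1$ almost everywhere on $B$. Its derivative is then almost everywhere an orientation preserving linear isometry. Such a Lipschitz map is a smooth local isometry, by the Riemannian form of Liouville's theorem \cite{KMS}. By compactness, $f$ is uniformly close on $B$ to an element of $G$. In particular, $f|_B$ has degree one at every point of $f(B(x,5))$.

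Let $p,q\in B(x,2)$ and $U=B(p,3)\cup B(q,3)$. For almost every point of $f(U)$, the number of preimages in $B$ with positive Jacobian exceeds by one the number with negative Jacobian. Hence
\[\vol U-t\leq\int_U\Jac f\leq\vol f(U)+\int_B\max(-\Jac f,0)\leq\vol f(U)+t.\]
On the other hand, $f(U)\subset B(fp,3)\cup B(fq,3)$. As a function of the distance between the centers, the volume of a union of two balls of radius $3$ has derivative bounded below by a positive constant on $[0,4]$. So $\delta(p,q)\leq Ct$, and Lemma \ref{lem:gram} applies.
\end{proof}

\begin{lemma}\label{lem:glue}
If $W$ is connected and has diameter at most $R$, then on $\NN_{1/2}(W)$ the map $f$ is within $C_R\int_{\NN_1(W)}\eps$ of an isometry.
\end{lemma}

\begin{proof}
Take a maximal $1/10$-separated set $\{x_i\}$ in $W$. Each ball $B(x_i,1/10)$ contains a point where $\eps\leq C\int_{\NN_1(W)}\eps$. This gives an isometry $g_i$ which approximates $f$ with this error on $B(x_i,9/10)$. If $d(x_i,x_j)\leq3/10$, then $g_i$ and $g_j$ are close on a ball of radius $1/2$. Such pairs form a connected graph of bounded size, so any one of the $g_i$ works.
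\end{proof}

\begin{lemma}\label{lem:chain}
There is $\eta_0>0$ with the following property. Let $\sigma$ be a unit speed geodesic and $t_0<\dots<t_N$. For $1\leq i\leq N$, suppose that $f$ is within $\eta_i$ of an isometry $g_i$ on $B(\sigma(t_{i-1}),1/2)\cup B(\sigma(t_i),1/2)$. If $\sum_{i\geq1}\eta_i\leq\eta_0$, then $\delta(\sigma(t_0),\sigma(t_N))\leq1$.
\end{lemma}

\begin{proof}
Consider the path which equals $g_i\sigma$ on $(t_{i-1},t_i)$. Its jumps in position and direction have total size at most $C\eta_0$. Let $b$ be the Busemann function centered at the backward endpoint of $g_1\sigma$, and let $\alpha$ be the angle between the path and $\nabla b$. Initially $\alpha=0$, and $\alpha'=-\sin\alpha$ between jumps. Hence $\alpha\leq C\eta_0<\pi/2$ throughout, and
\[\int(1-\cos\alpha)\,dt\leq\int\sin\alpha\,dt\leq C\eta_0.\]
It follows that $b(f\sigma(t_N))-b(f\sigma(t_0))\geq t_N-t_0-C\eta_0$.
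\end{proof}

We come to the main estimate. It bounds $\eps$ at a point of an open set by an integral of $D$ along the boundary. We use the upper half space model $\{(w,y)\in\R^{n-1}\times\R^+\}$.

\begin{proposition}\label{prop:box}
Let $n\geq3$. There are positive constants $\Lambda,R_1,\eps_0$, depending only on $n$, with the following property. Set $x=(0,1)$ and
\[Q=\{(w,y):|w|+8y\leq\Lambda\},\qquad Q^-=Q\cap\{y\leq1/10\}.\]
Let $T$ be an open set containing $x$ such that $T\cap Q$ is bounded in $\H^n$. If $\eps\leq\eps_0$ on $\NN_{R_1}(T)\cap Q^-$, then
\[\eps(x)\leq C\int_{\NN_{R_1}(Q)\cap\NN_{R_1}(\partial T)}D\,y^{\,n-5/4}.\]
\end{proposition}

\begin{proof}
Let $K$ be a large constant, to be fixed below. For $z=(w,y)$ and a horizontal unit vector $\theta$, consider the geodesic with highest point $z$ and direction $\theta$. Let $\sigma(z,\theta)$ be its part above height $y/K$, and let $a(z)$ be the mean over $\theta$ of the loss of $\sigma(z,\theta)$.

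\emph{Step 1. The function $a$ controls $\eps$.} Let $V$ be the unit ball centered at $(10e_1,1)$. A pair $(p,q)\in B(x,2)\times V$ lies on a nonvertical geodesic. It is smoothly parametrized by the highest point $z$, the direction $\theta$, and the signed distances from $z$ to $p$ and $q$. These parameters range over a bounded set, with Jacobian bounded above and below. For large $K$ we have $[p,q]\subset\sigma(z,\theta)$. By Lemma \ref{lem:gram} and homogeneity, there is $R_0$, independent of $K$, such that
\begin{equation}\label{eq:epsa}
\eps(z)\leq C\int_{B(z,R_0)}a\qquad\text{for all }z.
\end{equation}
We take $\Lambda=9e^{R_0}$, so that $B(x,R_0)\subset Q$, and we require $K\geq10\Lambda$.

\emph{Step 2. Diagonals and sides of a square.} For $z=(w,y)$ put
\[h=\frac{y}{\sqrt{2K^2-1}},\qquad s=\sqrt{y^2-h^2},\qquad\kappa=\frac{K}{\sqrt{2K^2-1}}.\]
Since $n\geq3$, we can choose orthonormal horizontal vectors $\theta_1,\theta_2$. Let $x_1,\dots,x_4$ be the points $(w\pm s\theta_i,h)$, in cyclic order. The diagonals of this square contain $\sigma(z,\theta_1)$ and $\sigma(z,\theta_2)$. Each side is a segment $\sigma(z',\theta')$, where
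\[z'=\bigl(w+s(\pm\theta_1\pm\theta_2)/2,\ \kappa y\bigr),\qquad\theta'\in\{(\theta_1\pm\theta_2)/\sqrt2\}.\]
The lengths $d_s$ of the sides and $d_d$ of the diagonals satisfy $\cosh d_s=2K^2-1$ and $\cosh d_d=4K^2-3$.

The diagonals have the same length and midpoint, so $x_1+x_3=x_2+x_4$ in $\R^{n,1}$. Put $v=fx_1+fx_3-fx_2-fx_4$. Expanding $\langle v,v\rangle$ gives the Lorentzian form of Euler's quadrilateral identity:
\begin{align*}
\sum_{\text{diagonals}}\bigl(\cosh d_d-\cosh d(fx_i,fx_j)\bigr)&\\
=\sum_{\text{sides}}\bigl(\cosh d_s-\cosh d(fx_i,fx_j)\bigr)&+\tfrac12\langle v,v\rangle.
\end{align*}
Let $W_z$ be the disc $\{(w',h):|w'-w|\leq s\}$, and let $t(z)$ be the least uniform distance on $W_z$ from $f$ to an isometry. Then $\langle v,v\rangle=O_K(t(z)^2)$, and all six losses are at most $2t(z)$. Therefore
\begin{equation}\label{eq:square}
\frac12\sum_{\text{diagonals}}\delta\leq\frac\lambda4\sum_{\text{sides}}\delta+C_K\,t(z)^2,\qquad\lambda=\frac{2\sinh d_s}{\sinh d_d}.
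\end{equation}
As $K\to\infty$, we have $\lambda\kappa^{1/4}\to2^{-1/8}<0.92$. We now fix $K$ with $\lambda\kappa^{1/4}\leq0.95$.

\emph{Step 3. Integration.} Let $z\in T\cap Q$. Suppose that $(w',y')$ is one of the points $z'$, or lies in $\NN_{R_0+1}(W_z)$. Then $y'\leq3y/4$ and $|w'-w|\leq2y$. So it belongs to $Q\cap\NN_R(T)$, for a fixed $R\geq R_0$. Moreover $\NN_1(W_z)\subset Q^-$. If $R_1\geq R$, then Lemma \ref{lem:glue}, the hypothesis and \eqref{eq:epsa} give
\[t(z)^2\leq C\Bigl(\int_{\NN_1(W_z)}\eps\Bigr)^2\leq C\eps_0\int_{\NN_{R_0+1}(W_z)}a.\]

Let $d\nu=y^{-5/4}\,dw\,dy=y^{n-5/4}\,d\vol$. For a fixed frame and fixed signs, the map $z\mapsto z'$ pushes $\nu$ to $\kappa^{1/4}\nu$. For a uniformly distributed frame, $\theta'$ is uniformly distributed. Integrating \eqref{eq:square} over $z\in T\cap Q$ and over all frames, and using Fubini's theorem on the error term, we obtain
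\[\int_{T\cap Q}a\,d\nu\leq(0.95+C\eps_0)\int_{\NN_R(T)\cap Q}a\,d\nu.\]
The left side is finite. For small $\eps_0$ we can absorb the part of the right side which lies in $T$. Together with \eqref{eq:epsa}, this gives
\[\eps(x)\leq C\int_{\NN_R(\partial T)\cap Q}a\,d\nu.\]
Finally, Lemmas \ref{lem:glue} and \ref{lem:rigid} give $a(z)\leq C\int_{B(z,R')}D$ for a fixed $R'$. Take $R_1=R+R'$.
\end{proof}

\section{Crossing the thin part}\label{sec:thin}

In this section $\Ga$, $\rho$ and $f$ are as in Theorem \ref{thm:contraction}. The functions $D$ and $\eps$ descend to $M$. Define
\[E(x)=\int_MD(z)\,e^{-d_M(x,z)/2}\,dz.\]
Then $E(x')\leq e^{d(x,x')/2}E(x)$, and $E$ tends to $0$ at infinity in $M$ by dominated convergence. By Section \ref{sec:prethin} and Lemmas \ref{lem:rigid} and \ref{lem:glue},
\begin{equation}\label{eq:thick}
\begin{gathered}
\text{if $x$ is within $R$ of a thick point, then}\\
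\text{$f$ is within $C_RE(x)$ of an isometry on $B(x,R)$.}
\end{gathered}
\end{equation}
We call a segment of $\H^n$ \emph{minimizing} if its projection to $M$ is a shortest path.

\subsection{Dimension two}
Let $n=2$. The boundary circles of the thin part of $M$ have length at most $2$. Consider a minimizing segment $[p,q]$ of length greater than $10$, with endpoints in $\partial T$ and interior in $T$. Its endpoints must project to different circles. So $T$ is a tube, and $p,q$ lie on opposite sides of its axis.

\begin{lemma}\label{lem:collar}
In this situation, if $t=E(p)+E(q)$ is small, then $f$ is within $Ct$ of a single isometry on $B(p,1)\cup B(q,1)$.
\end{lemma}

\begin{proof}
Let $a_u$ be the translation by $u$ along the axis, let $c=a_\ell$ generate $\Ga_T$ with $\ell>0$, and let $r$ be the radius of $T$. Write $q=a_\tau q^*$, where $q^*$ is the reflection of $p$ in the axis. Minimality gives $|\tau|\leq\ell/2$, and so $r\geq4$.

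Identify $\mathfrak{so}(2,1)$ equivariantly with $\R^{2,1}$, and put
\[\xi=(c-c^{-1})/2,\qquad\xi'=(\rho(c)-\rho(c)^{-1})/2.\]
Then $\xi$ is $\sinh\ell$ times a unit normal of the axis. So $\langle\xi,\cdot\rangle=\pm\sinh\ell\sinh r$ on the two components of $\partial T$. Since $\cosh r\sinh(\ell/2)=\sinh(\mu/2)$, this number is comparable to $1$. The same holds for the Euclidean norm of $\xi$ in a frame at $p$ or at $q$.

By \eqref{eq:thick} and Lemma \ref{lem:rigid}, there are $g_p,g_q\in G$ within $Ct$ of $f$ on $B(p,3)$ and $B(q,3)$ respectively. Equivariance gives $g_p^{-1}\xi'=\xi+O(t)$ in a frame at $p$, and likewise at $q$. Using invariance under $c$, we get
\[\langle\xi',fx\rangle=\langle\xi,x\rangle+O(t)\qquad\text{for all }x\in\partial T.\]
Thus $\langle\xi',\cdot\rangle$ takes both signs on $\H^2$, so $\rho(c)$ is hyperbolic. Its translation length satisfies $\ell'\leq\ell$, since $f$ is a contraction. The points $fp$ and $fq^*$ lie on opposite sides of its axis, at distance at most $2r$ from each other. One of them is within $r$ of that axis, which forces $\sinh\ell'\geq(1-Ct)\sinh\ell$.

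After composing $f$ with an element of $G$ and conjugating $\rho$, we may assume that $\rho(c)=a_{\ell'}$. Then $\xi'=(1+O(t))\xi$, and so $g_p^{-1}\xi=\xi+O(t)$. Away from the origin, $G$ acts locally transitively on the level sets of the quadratic form, uniformly on compact sets. The stabilizer of $\xi$ is $\{a_u\}$. Hence $f$ is within $Ct$ of some $a_s$ on $B(p,1)$, and of some $a_{s'}$ on $B(q,1)$. We may assume $s=0$.

The function $\phi(u)=d(p,a_uq^*)$ satisfies $\cosh\phi(u)=\cosh^2r\cosh u+\sinh^2r$. It is even, and $\phi'(u)\geq\tanh(u/2)$ for $u>0$. The contraction property for the pair $p,c^kq$ gives
\[\phi(\tau+k\ell'+s')\leq\phi(\tau+k\ell)+Ct.\]
Choose $k$ such that $\tau+k\ell$ has the sign of $s'$ and absolute value in $[1,2]$. Then $k\ell'=k\ell+O(t)$, and we conclude that $|s'|\leq Ct$.
\end{proof}

\subsection{Higher dimensions}
For the rest of the section let $n\geq3$.

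\begin{lemma}\label{lem:rank}
There is no cusp of rank $n-2$.
\end{lemma}

\begin{proof}
Suppose that $\Ga_T$ fixes $\infty$ and acts cocompactly on a hyperplane of $\R^{n-1}$. Then it contains a nontrivial translation $c$. Let $\tau_k$ be the translation by $k$ orthogonal to the hyperplane. It commutes with the subgroup of $\Ga_T$ which preserves each side. Choose a point $x$ at which the least nontrivial displacement of this subgroup equals $\mu$. For large $k$, the points $\tau_kx$ lie on $\partial T$. They tend to infinity in $\Ga_T\backslash\H^n$, and hence in $M$.

By \eqref{eq:thick} and equivariance, there are isometries $h_k$ with $h_k^{-1}\rho(c)h_k\to c$. So $\rho(c)$ is unipotent and nontrivial. Then both $d(O,c^jO)$ and $d(O,\rho(c)^jO)$ equal $2\log j+O(1)$, contrary to \eqref{eq:proper}.
\end{proof}

To each remaining component $T$ we attach a $\Ga_T$-invariant function $r$ on $\H^n$, with level sets $\Sigma_r$. For a cusp of rank $n-1$ at $\infty$, we take $r=-\log y$. In the other cases $r$ is the distance to an invariant totally geodesic subspace $A$ of codimension at least two. Here $A$ is the axis of the tube, or the vertical subspace over the invariant affine subspace of the cusp.

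When $A$ is defined, $\Sigma_r$ is the product of $A$ and a unit sphere, with metric $\cosh^2r\,g_A+\sinh^2r\,g_S$, and $\Ga_T$ respects this product. Two of its points $z=(a,u)$ and $z'=(a',u')$ satisfy
\begin{equation}\label{eq:fermi}
\cosh d(z,z')=1+\cosh^2r\,(\cosh d(a,a')-1)+\sinh^2r\,(1-\cos\angle(u,u')).
\end{equation}
Thus, in all cases, points of $\Sigma_r$ at distance at most $R$ in $\H^n$ are at distance at most $C_R$ in $\Sigma_r$.

For a point $x\notin A$, choose coordinates in which $x=(0,1)$ and $\nabla r$ points downward at $x$. Let $Q_x$ and $Q_x^-$ be the corresponding sets of Proposition \ref{prop:box}. There is a constant $R_2\geq1$ such that, if $r(x)\geq R_2$, every $z=(w,y)\in\NN_{R_1}(Q_x)$ has the following properties:
\begin{enumerate}
\item[(a)] $r(z)\geq1$ and $|r(z)-r(x)+\log y|\leq1$;
\item[(b)] the projections of $z$ and $x$ to $A$ are at distance at most $Ce^{-r(x)}$;
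\item[(c)] the gradient line of $r$ through $z$ meets $\Sigma_{r(x)}$ within distance $C$ of $x$.
\end{enumerate}
Indeed, put $Y=e^{r(x)}$, and let $\bar z$ be the projection of $z$. The subspace $A$ contains $\bar x=(0,Y)$ and lies in the hemisphere of radius $Y$ about the origin. The Euclidean norm $|z|$ is bounded, and
\[\sinh r(z)\geq\frac{Y^2-|z|^2}{2yY},\qquad\cosh r(z)\cosh d(\bar z,\bar x)=\frac{Y^2+|z|^2}{2yY}.\]
This gives (a) and (b). It also gives $d(z,x)+d(x,\bar z)\leq d(z,\bar z)+C$, and hence (c). For a cusp of rank $n-1$, we have $r(z)=r(x)-\log y$, and (c) holds for every $x$.

We say that $T$ is \emph{flat} if it is a cusp of rank $n-1$, or a tube and $n=3$. In these cases $\Ga_T\backslash\Sigma_r$ is a compact flat manifold, whose diameter increases with $r$. We let $r_T$ be the least $r$ such that $r\geq R_2$ if $A$ is defined, and $\operatorname{diam}(\Ga_T\backslash\Sigma_r)\geq1$ if $T$ is flat.

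\begin{lemma}\label{lem:count}
Let $r\geq r_T$ and $0<s\leq R$. The intersection of a $\Ga_T$-orbit in $\Sigma_r$ with a ball of radius $R$ can be covered by $C_R\,s^{-(n-2)}$ balls of radius $s$.
\end{lemma}

\begin{proof}
Suppose that $T$ is flat. The translation lattice of $\Ga_T\backslash\Sigma_r$ has bounded index in its fundamental group, and covering radius at least $1$. By the transference theorem in the geometry of numbers \cite[Chapter XI]{Ca}, the dual lattice has a nonzero vector of length at most $C$. So the lattice lies in a union of parallel hyperplanes of $\R^{n-1}$ with spacing at least $1/C$. Boundedly many of them meet a ball of radius $R$, and the bound follows.

Suppose that $T$ is a cusp of rank $k\leq n-3$. A subgroup of bounded index acts on the sphere factor through a maximal torus of $\SO(n-1-k)$. So an orbit lies in boundedly many sets, each a product of a horosphere of $A$ with at most $\lfloor(n-1-k)/2\rfloor$ round circles. Such a product has dimension at most $n-2$, and the covering bound holds uniformly for each factor. For a tube with $n\geq4$, use the product of the axis with at most $\lfloor(n-1)/2\rfloor$ circles. Its dimension is again at most $n-2$.
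\end{proof}

\begin{lemma}\label{lem:outer}
There are a constant $C_1$ and a compact set $M_1\subset M$ such that $\eps(x)\leq C_1E(x)$ whenever $x\in T$, $r(x)\geq r_T$, and $x$ projects outside $M_1$.
\end{lemma}

\begin{proof}
Let $x\in T$ with $r(x)\geq r_T$. We first estimate the integral in Proposition \ref{prop:box}. Put $Z=\NN_{R_1}(Q_x)\cap\NN_{R_1}(\partial T)$. The lifts to $Z$ of a point of $M$ lie in boundedly many $\Ga_T$-orbits, because boundedly many thin components come within $R_1$ of any one of these lifts.

Consider the orbit of $z\in Z$, and set $s=e^{r(x)-r(z)}$. By (a), its points in $Z$ have height comparable to $s$, and $s\leq Ce^{-d_M(x,z)}$. By (c), they project along gradient lines into a bounded ball of $\Sigma_{r(x)}$. A ball of radius $s$ there corresponds to a bounded subset of $\Sigma_{r(z)}$. This subset contains boundedly many points of the orbit, since $z$ is within $R_1$ of a thick point. Lemma \ref{lem:count} now gives
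\[\sum_{z'\in Z\cap\Ga_Tz}y(z')^{n-5/4}\leq Cs^{-(n-2)}s^{n-5/4}=Cs^{3/4}\leq Ce^{-d_M(x,z)/2}.\]
Consequently
\begin{equation}\label{eq:unfold}
\int_ZD\,y^{n-5/4}\leq CE(x).
\end{equation}

It remains to check the hypotheses of Proposition \ref{prop:box}. Call the points of $T\cap Q_x^-$ the \emph{children} of $x$, and define descendants by iteration. By (a), the function $r$ increases by at least $1$ in each generation. By (b), when $A$ is defined, the sets $Q_{x'}$ project to a uniformly bounded neighborhood of $\bar x$, where $x'$ ranges over $x$ and its descendants.

The function $r$ is bounded above on the part of $T$ which projects to this neighborhood. Indeed, only finitely many elements of $\Ga_T$ move a point of that part less than $\mu$. None of the nontrivial ones has a fixed point in $A$, so \eqref{eq:fermi} bounds $r$. For a cusp of rank $n-1$, the function $r$ is bounded above on all of $T$. In every case there are finitely many generations, and each $T\cap Q_{x'}$ is bounded.

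Choose $C_1$ larger than the product of the constants in Proposition \ref{prop:box} and \eqref{eq:unfold}, and such that $\eps\leq C_1E$ within distance $R_1$ of the thick part. Assume that
\begin{equation}\label{eq:far}
C_1E\leq\eps_0\quad\text{on }\NN_{R_1}(T)\cap Q_{x'}\text{ for all such }x'.
\end{equation}
If $\eps\leq C_1E$ at all children of $x'$, then $\eps\leq\eps_0$ on $\NN_{R_1}(T)\cap Q_{x'}^-$. So Proposition \ref{prop:box} gives $\eps(x')\leq C_1E(x')$. By downward induction on the generation, $\eps(x)\leq C_1E(x)$.

Finally we verify \eqref{eq:far} outside a compact set. The set $\{C_1E\geq\eps_0\}$ is compact in $M$, so up to the action of $\Ga$ only finitely many components come within $R_1$ of it. If such a component is a tube or a cusp of rank $n-1$, then $T\cap\{r\geq r_T\}$ has bounded image in $M$, and we include this image in $M_1$. For a cusp of smaller rank, let $x$ tend to infinity in $\Ga_T\backslash\H^n$. Along a subsequence, either $r(x)\to\infty$ or $\bar x$ tends to infinity in $\Ga_T\backslash A$. By (a) and (b), the same holds uniformly on the sets $Q_{x'}$. Since $\Ga_T\backslash\NN_{R_1}(T)\to M$ is proper, \eqref{eq:far} eventually holds.
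\end{proof}

\begin{proposition}\label{prop:thin}
There is a compact set $M_2\subset M$ such that $\eps(x)\leq CE(x)$ whenever $x$ projects outside $M_2$ and lies on a minimizing segment with thick endpoints.
\end{proposition}

\begin{proof}
By \eqref{eq:thick}, we may assume that $x$ lies in a thin component $T$. We claim that $r(x)\geq r_T-R_3$ for a uniform constant $R_3\geq1$. This is trivial when $A$ is defined and $r_T$ is bounded. Otherwise $T$ is flat, and $\Ga_T\backslash\Sigma_{r_T}$ has diameter $1$. For a uniform $C$, the quotient $\Ga_T\backslash\Sigma_{r_T-C}$ then has diameter less than $\mu/2$, so all points with $r\leq r_T-C$ are thin. If $r(x)<r_T-C-1$, the segment contains two points of $\Sigma_{r_T-C}$ at distance at least $2$. This contradicts minimality, and proves the claim.

Put $r'=r(x)+R_3+1$. Through each $p\in B(x,1)$ choose a geodesic on which $r$ is smallest at $p$. If $A$ is defined, choose it in a plane perpendicular to $A$. In both directions, this geodesic meets $\Sigma_{r'}$ within a bounded distance of $p$. By the remark following \eqref{eq:fermi}, all these intersection points lie in an intrinsic ball $W\subset\Sigma_{r'}$ of bounded radius.

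Every point of $\NN_1(W)$ has $r\geq r_T$, and either lies in $T$ or is within a bounded distance of $\partial T$. So when $x$ is far enough in $M$, Lemma \ref{lem:outer} and \eqref{eq:thick} give $\eps\leq CE(x)$ on $\NN_1(W)$. By Lemma \ref{lem:glue}, after composing with an isometry we may assume that $f$ is within $CE(x)$ of the identity on $\NN_{1/2}(W)$.

Seen from $p$, this set contains balls of definite visual radius around two opposite directions. Hence \eqref{eq:opposite} applies to some $q\in\NN_{1/2}(W)$, with a uniform $\alpha>0$. We get $d(p,fp)\leq CE(x)$ for all $p\in B(x,1)$.
\end{proof}

\section{Compactness of the thick part}\label{sec:proof}

We keep the assumptions of Theorem \ref{thm:contraction}, with $n\geq2$. Since $\Ga$ is not elementary, the thick part is nonempty, and we take $O$ to be thick. Condition \eqref{eq:proper} says that $\delta(O,\ga O)\to\infty$.

\begin{proposition}\label{prop:loss}
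There is a constant $C_2$ such that $\delta(O',x)\leq C_2$ for every thick point $x$ and every point $O'\in\Ga O$ nearest to $x$.
\end{proposition}

\begin{proof}
We may assume that $O'=O$. Let $\sigma$ be the minimizing segment from $O$ to $x$. Consider times $t_i\geq t_0$, with at most $10$ of them in any unit interval. Since $d_M(O,\sigma(t))=t$,
\begin{align*}
\sum_iE(\sigma(t_i))&\leq\int_MD(z)\sum_ie^{-|t_i-d_M(O,z)|/2}\,dz\\
&\leq C\int_MD(z)\min\bigl(1,e^{(d_M(O,z)-t_0)/2}\bigr)\,dz.
\end{align*}
This tends to $0$ as $t_0\to\infty$, uniformly in $x$.

For $n\geq3$, subdivide $\sigma$ after time $t_0$ into steps of length $1/2$, with one shorter final step. For a fixed large $t_0$, Proposition \ref{prop:thin} and Lemma \ref{lem:chain} give $\delta(\sigma(t_0),x)\leq1$. Hence $\delta(O,x)\leq2t_0+1$. This bound is trivial if $\sigma$ is shorter than $t_0$.

For $n=2$, use each passage through the thin part of length greater than $10$ as a single step, and apply Lemma \ref{lem:collar} to it. The rest of $\sigma$ is within distance $5$ of the thick part. Subdivide it as before and use \eqref{eq:thick}. If $t_0$ falls inside a long passage, start at the end of that passage instead. This costs a bounded length, because only finitely many tubes of $M$ meet the closed ball of radius $t_0$ about $O$.
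\end{proof}

\begin{lemma}\label{lem:angle}
Let $x_k$ be thick points tending to infinity in $M$, and let $x_k'$ be thick points at bounded distance from $x_k$. Let $O_k,O_k'\in\Ga O$ be nearest to $x_k,x_k'$ respectively. Then the angle at $x_k$ between $O_k$ and $O_k'$ tends to $0$.
\end{lemma}

\begin{proof}
Suppose that the angle is at least $\alpha>0$ along a subsequence. Then $d(O_k,O_k')\to\infty$. By Proposition \ref{prop:loss}, the losses $\delta(O_k,x_k)$ and $\delta(O_k',x_k)$ are bounded by some $C_3$.

Fix a large $R$, and let $p_k\in[x_k,O_k]$ be at distance $R$ from $x_k$. By \eqref{eq:thick}, $f$ is within $o(1)$ of an isometry on $B(x_k,R+1)$. Moreover
\[d(fx_k,fp_k)+d(fx_k,fO_k)-d(fp_k,fO_k)\geq2R-C_3-o(1).\]
So the angle at $fx_k$ between $fp_k$ and $fO_k$ is $O(e^{C_3/2-R})$. The same applies to $O_k'$. For large $R$ and $k$, the angle at $fx_k$ between $fO_k$ and $fO_k'$ is therefore at least $\alpha/2$. It follows that
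\[d(fO_k,fO_k')\geq d(fO_k,fx_k)+d(fx_k,fO_k')-C_\alpha\geq d(O_k,O_k')-2C_3-C_\alpha.\]
This contradicts \eqref{eq:proper}.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:contraction}}
Suppose that the thick part of $M$ is not compact. Call a unit vector \emph{$R$-good} if its base point is thick and at distance at least $R$ from $\Ga O$, and it makes an angle at most $\mu/4$ with the direction pointing away from some nearest orbit point. We claim that for some $R\geq2$, the time one map of the geodesic flow sends $R$-good vectors to $R$-good vectors.

Otherwise, for each $k\geq2$ choose a $k$-good vector $v_k$ whose image $v_k'$ is not $k$-good. After conjugating $\Ga$, we may assume that $v_k$ is based at $x=(0,1)$, and that its nearest orbit point $O_k$ lies vertically above $x$. Let $z_k$ be the base point of $v_k'$. Passing to a subsequence, $v_k$ converges and $z_k\to z$. Here $d(z,z_0)<\mu/3$, where $z_0=(0,e^{-1})$.

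We first show that $z_k$ is thick for large $k$. If not, there are nontrivial group elements $c_k$ with $d(z_k,c_kz_k)<\mu$. We may assume that they converge to $c\in G$, so that
\[d(x,cx)\geq\mu\geq d(z,cz).\]
The point $c_kx$ is thick, with nearest orbit point $c_kO_k$. So Lemma \ref{lem:angle} shows that $c$ fixes $\infty$. The inequalities $d(c_k^{\pm1}x,O_k)\geq d(x,O_k)$ show that $c$ preserves heights. Then
\[\sinh\bigl(d(z_0,cz_0)/2\bigr)=e\sinh\bigl(d(x,cx)/2\bigr)\geq\sinh\mu.\]
Hence $d(z,cz)\geq2\mu-2\mu/3>\mu$, a contradiction.

Now let $O_k'$ be an orbit point nearest to $z_k$. By Lemma \ref{lem:angle}, the points $O_k'$ converge to the ideal point $\infty$. The angle between a geodesic and the downward direction decreases strictly unless it is $0$ or $\pi$. So $v_k'$ satisfies the angle condition for large $k$. Also $z$ is lower than $x$, so eventually $d(z_k,O_k')\geq d(x,O_k')\geq k$. Thus $v_k'$ is $k$-good, and the claim follows.

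Take a thick point at distance at least $R$ from $\Ga O$. The $R$-good vectors at this point contain an open set of directions, and their rays stay at distance at least $R-1$ from $\Ga O$. So an open cone contains no orbit point. This is impossible, because the limit set is $\partial_\infty\H^n$. Hence the thick part is compact, and $\Ga$ is a lattice.\qed

\subsection*{Proof of Theorem \ref{thm:main}}
By Theorem \ref{thm:Kassel}, we may write $\Delta=\Ga_\rho$ with \eqref{eq:proper}. Proposition \ref{prop:exists} provides an equivariant contraction $f$.

Suppose that the limit set of $\Ga$ is not the whole sphere. Let $\pi$ be the nearest point projection onto its convex hull. If the limit set is a point or is empty, project instead onto an invariant horoball or a point. Then $f\circ\pi$ is an equivariant contraction, and its Jacobian vanishes almost everywhere outside this convex set. The complement of the convex set contains a half space which embeds in $M$. Proposition \ref{prop:volume} then gives $\vol(\Delta\backslash G)=\infty$, a contradiction.

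So the limit set is the whole sphere, and $1+(-1)^n\Jac f$ is integrable on $M$. For odd $n$, apply Theorem \ref{thm:contraction}. For even $n$, apply it to $\iota f$ and $\iota\rho\iota^{-1}$, where $\iota$ is a reflection fixing $O$.\qed

\subsection*{Proof of Corollary \ref{cor:class}}
Theorems \ref{thm:main} and \ref{thm:GK} show that every torsion free proper group of finite covolume has the stated form. Conversely, an equivariant map $f$ with Lipschitz constant $L<1$ gives (2), and hence properness by Theorem \ref{thm:Kassel}. The volume is finite by Proposition \ref{prop:volume}. As in \cite{GK}, sending $g\in G$ to the fixed point of $gf$ induces the fibration in (1).\qed

\section{Further discussions}\label{sec:further}

\subsection*{Quotients of small volume}
Siegel's theorem bounds the number of generators in terms of the area. No such bound holds here, even for $n=2$. Map an ideal triangle conformally onto a triangle with all angles equal to $\theta<\pi/3$, and extend by Schwarz reflection. This gives a holomorphic map $h:\H^2\to\H^2$, equivariant for a representation of the thrice punctured sphere group. We have $\|dh\|<1$ by the Schwarz lemma, and $\|dh\|\to0$ in the cusps. So its Lipschitz constant is less than $1$.

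After composing $h$ with a reflection, Proposition \ref{prop:volume} gives a quotient of volume $2\pi-2(\pi-3\theta)=6\theta$. Taking finite covers and letting $\theta\to0$, we get quotients with arbitrarily many cusps and arbitrarily small volume. Thus Theorem \ref{thm:main} cannot be proved by assigning a definite volume to each cusp or generator.

\subsection*{Torsion}
We used the absence of torsion in Lemma \ref{lem:outer}, to know that there are finitely many generations. In an orbifold the thin part follows the singular locus out to infinity. Since the singular locus has codimension at least two, we expect that the argument of Proposition \ref{prop:thin} can be used to go around it, but we have not carried this out.

\subsection*{Other homogeneous spaces}
Tholozan's question for general homogeneous spaces remains open. The next case is the group manifold $\mathrm{SU}(n,1)$. Theorem \ref{thm:Kassel} still holds there, but our construction of a contraction relies on the Kirszbraun--Valentine theorem, and hence on constant curvature.

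\end{document}
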